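\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Leb}{Leb}

\title{Convergence of First Passage Percolation\\ to the Brownian Web Landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent In i.i.d.\ first passage percolation on $\Z^2$, the limit shape has a flat piece when the edges of least weight form a supercritical oriented percolation. We determine the diffusive scaling limits of the passage times at the end of this flat piece, for directed and undirected models. If the least weight is isolated, the limit is the Brownian web landscape. This proves a conjecture of Ransford, Vet\H o and Vir\'ag. If the weight law is regularly varying with index $\beta$ above its minimum, the limit is a new landscape with scaling exponents $-1/\beta:1:2$. There are no other nondegenerate limits. We also obtain exact limit laws for point-to-point passage times, and finite-dimensional convergence of the dynamical model. The proof describes the boundaries of balls by a martingale problem, which is shown to be well posed by duality.
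\end{abstract}

\section{Introduction}
\subsection{Background}
The Brownian web distance $D_{BR}$ of Vet\H o and Vir\'ag \cite{VV} counts how often one must switch between paths of the Brownian web to travel from one space-time point to another. It has scaling exponents $0:1:2$. It is the limit of the corresponding distance for coalescing simple random walks \cite{VV}, and for walks that may cross \cite{Bel}. Its one-sided version is the \emph{Brownian web landscape} \cite{RVV},
$$\B(x,s;y,t)=\inf_{z\ge y}D_{BR}((x,s),(z,t)),\qquad s<t.$$
One sets $\B=0$ when $s=t$ and $y\le x$, and $\B=\infty$ in the remaining cases.

These convergence results concern models made out of coalescing walks. The wider interest of $\B$ lies in the prediction that it also governs ordinary first passage percolation (FPP), in the direction where the flat part of the limit shape ends. Ransford, Vet\H o and Vir\'ag prove this for the exactly solvable Sepp\"al\"ainen--Johansson model. They conjecture it for directed FPP with Bernoulli weights on all edges \cite[Conjecture 10.3]{RVV}.

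\subsection{Our contributions}
We prove the conjecture, extend it to undirected FPP, and find what replaces $\B$ for other weight laws. Write $\vec p_c$ for the critical value of oriented bond percolation.

\begin{theorem}\label{intro}
Give the edges of $\Z^2$ i.i.d.\ weights $a+\tau_e$, where $\tau_e\in[0,\infty]$ and $\P(\tau_e=0)\in(\vec p_c,1)$. Consider directed FPP, or undirected FPP with $a>0$. Subtract $a(w_1+w_2-v_1-v_2)$ from the passage time from $v$ to $w$, and rescale the endpoints diffusively along a boundary direction of the percolation cone.
\begin{itemize}
\item[(a)] Suppose the positive values of $\tau_e$ have essential infimum $\delta_0>0$, finite in the directed case. Then the passage times converge in law, in the epigraph sense, to $\delta\B$. Here $\delta=\delta_0$ in the directed model and $\delta=\min(\delta_0,2a)$ in the undirected model.
\item[(b)] Suppose $\P(0<\tau_e\le u)$ is regularly varying at $0$ with index $\beta\in(0,\infty)$. Then the passage times, divided by a sequence $n^{-1/(2\beta)+o(1)}$, converge in the same sense to a landscape $\B_\beta$ that depends only on $\beta$.
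\item[(c)] Whatever the law of $\tau_e$, any normalization under which the passage times between half-lines have nondegenerate limits produces a multiple of $\B$ or of some $\B_\beta$.
\end{itemize}
\end{theorem}

Precise statements are in Section \ref{main}. Part (a) includes the chemical distance of Bernoulli bond percolation with $\vec p_c<p<1$, for which the limit is $2\B$.

Our approach is to follow the right boundaries of balls, for several centres and radii at once. When two boundaries are apart, they move independently. When they meet, a path can pay for one extra edge, and this pushes the outer boundary away from the inner one. If affordable edges are common, the result is reflection. If they have density of order $n^{-1/2}$, it is a sticky interaction. One martingale problem covers both cases. We prove that it has a unique solution by running a second solution backward in time. We verify it for percolation using a corrector for the right edge.

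\subsection{Additional remarks}
Epigraph convergence allows endpoints to move slightly, so it does not see the cost of reaching an infinite open cluster. Theorem \ref{point} shows how that cost enters when the endpoints are fixed.

We expect that $\B_\beta$ can also be built from the Poisson marking of the Brownian web in \cite{NRS}, with a price attached to each mark. We neither prove nor use this. We do not treat $p=\vec p_c$ or non-planar lattices.

\subsection{Related work}
The flat piece was discovered by Durrett and Liggett \cite{DL}, and its endpoints were located by Marchand \cite{Mar}. Auffinger and Damron \cite{AD} proved that the shape is differentiable there. Zhang \cite{Zha} studied the directed model.

For paths of zero cost, Galves and Presutti \cite{GP} and Kuczek \cite{Kuc} proved central limit theorems for the right edge. Sarkar and Sun \cite{SaS} proved convergence to the Brownian web. Schertzer and Sun \cite{ScS} showed that two nearby percolation parameters give a sticky pair of webs, and conjectured a dynamical version.

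For solvable models, Rahman \cite{Rah} related the transition in the Sepp\"al\"ainen--Johansson model to the largest GUE eigenvalue. Vet\H o \cite{Vet} computed the one-point limit of the Bernoulli-exponential model of Barraquand and Corwin \cite{BC}, and left open the existence of a limit process. His law turns out to be the one-point law of $\B_1$.

Our martingale problem is modelled on that of Howitt and Warren \cite{HW}, in the formulation through maxima of Schertzer, Sun and Swart \cite{SSS}. Duality is a classical route to uniqueness \cite{EK}. The restart coupling in Lemma \ref{mix} goes back to \cite{GP,Kuc}. The exploration in Lemma \ref{meet} is of the kind used in \cite{SaS}, and inequality \eqref{gain} adapts an argument of Durrett \cite{Dur}. Recovering a distance from countably many boundary curves follows the strategy of \cite{VV,Bel}.

\section{Definitions and preliminaries}
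\subsection{Basic definitions}
We use the coordinates $(x,t)=(v_1,v_1+v_2)$ and call $t$ the \emph{level}. The site $(x,t)$ is joined to $(x,t+1)$ by a vertical edge and to $(x+1,t+1)$ by a diagonal edge. A step is \emph{forward} if it raises the level and \emph{backward} otherwise. An edge is \emph{open} if $\tau_e=0$, and an \emph{open path} takes forward steps along open edges. A site \emph{percolates} if an infinite open path starts there, and \emph{percolates backward} if one ends there.

For $\xi\subset\Z$, let $r(\xi)=\sup\xi$. Let $\Phi_{s,t}\xi$ be the set of positions at level $t$ reached by open paths from $\xi\times\{s\}$. Lattice paths that cross must share a site. Hence, if $x\in\xi$ and $\Phi_{0,t}\{x\}$ is nonempty with minimum $l$, then
\begin{equation}\label{planar}
\Phi_{0,t}\xi\quad\text{and}\quad\Phi_{0,t}(\xi\cap[x,\infty))\quad\text{agree on }[l,\infty).
\end{equation}

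Epigraph convergence of lower semicontinuous functions on $\R^4$ takes place in the compact metric space used in \cite{VV,Bel,RVV}. We only need the following sufficient condition \cite[Lemma 2.1]{Bel}: for every $u\in\R^4$, all sequences $u_n\to u$ satisfy $\liminf f_n(u_n)\ge f(u)$, and some sequence $u_n\to u$ satisfies $\limsup f_n(u_n)\le f(u)$.

\subsection{Percolation models}
We treat two models together. In the \emph{bond model}, all edges have i.i.d.\ weights $\tau_e\in[0,\infty]$ with $\P(\tau=0)=p\in(\vec p_c,1)$. In the \emph{SJ model}, vertical edges have weight zero, and diagonal edges have i.i.d.\ weights with $\P(\tau=0)=p=1/2$. The SJ model serves only to identify limits. A \emph{random edge} is one whose weight is random.

Fix $b\in(0,\infty]$. The cost of a path is the sum of its weights $\tau_e$ plus $b$ times its number of backward steps. Let $T(v,w)$ be the least cost from $v$ to $w$. The recentred passage time of Theorem \ref{intro} is $T$, with $b=\infty$ in the directed case and $b=2a$ in the undirected case.

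Let $\alpha,\sigma,\kappa$ be the constants of Lemma \ref{input} below. The rescaled position of a site $(x,t)$ is
$$\Big(\frac{x-\alpha t}{\sigma\sqrt n},\ \frac tn\Big).$$
This follows the right boundary of the cone. In the bond model the left boundary is its mirror image. Given $a_n>0$, let $D_n:\R^4\to[0,\infty]$ equal $T(v,w)/a_n$ at the rescaled position of $(v,w)$, and $\infty$ elsewhere. The weight law will enter through
$$\Lambda_n(u)=\kappa\sigma^{-1}\sqrt n\;\P(0<\tau\wedge b\le a_nu),\qquad u>0.$$

For $z=(x,s)\in\R^2$, the \emph{half-line of $z$} consists of the sites at level $\lfloor ns\rfloor$ with rescaled position at most $x$. The \emph{front} $R_n(z,c,t)$ is the largest rescaled position at level $\lfloor nt\rfloor$ that can be reached from this half-line at cost at most $ca_n$. Let $S_n(y,t)$ be the least cost from the half-line of the origin to rescaled positions at least $y$ at level $\lfloor nt\rfloor$. Thus $S_n(y,t)\le ca_n$ if and only if $R_n(0,c,t)\ge y$.

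\subsection{Layered models and their martingale problem}
We will approximate $T$ by forward models with integer costs. Fix integers $k\ge1$, $K\ge0$, $m\ge1$, $\rho\ge2$ and rates $\nu_0,\dots,\nu_{m-1}\in[0,\infty)$. Let $I=\{1,\dots,k\}\times\{0,\dots,K\}$. The index $(j,c)$ stands for source $j$ with budget $c$. For $A\subset I$ and $x\in\R^I$, put
$$A-u=\{(j,c-u):(j,c)\in A,\ c\ge u\},\qquad x_A=\max_{i\in A}x_i,\qquad x_\emptyset=-\infty .$$

An \emph{arrow} leads from $(x,t)$ to $(x',t+1)$ with $|x'-x|\le\rho$, and has an integer cost. In a \emph{layered model}, each random edge is independently open with probability $p$, or an arrow of cost $u<m$ with probability $q_u$, where $\kappa\sigma^{-1}\sqrt n\,q_u\to\nu_u$. If $m\le K$, there are also arrows of cost $m$, of one of two kinds.
\begin{itemize}
\item \emph{Sparse:} they are placed by the same rule, with $q_m\le n^{-2/5}$ and $\sqrt n\,q_m\to\infty$.
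\item \emph{Dense:} they are determined by the open edges between the same two levels, and each arrow $(x,t)\to(x+2,t+1)$ is present with probability at least $p^3$.
\end{itemize}
Source $j$ starts at level $\lfloor ns_j\rfloor$ with sets $\xi_{j,c}$ that are left half-lines, increasing in $c$. Write $\xi_A=\bigcup_{i\in A}\xi_i$. The set $\xi_A(t+1)$ consists of $\Phi_{t,t+1}\xi_A(t)$ and, for each $u$, the heads of the arrows of cost $u$ with tail in $\xi_{A-u}(t)$. This rule for singletons implies it for all $A$. Let $X^n_i(t)$ be the rescaled position of $r(\xi_i(\lfloor nt\rfloor))$.

Let $\mathbb O=\{x\in\R^I:x_{j,c}\le x_{j,c+1}\}$. A continuous adapted $\mathbb O$-valued process $X$ \emph{solves the martingale problem} if, for every nonempty $A\subset I$,
\begin{equation}\label{MP}
dX_A=dM_A+\sum_{u<m}\nu_u\one\{X_{A-u}=X_A\}\,dt+dP_A,
\end{equation}
where:
\begin{itemize}
\item the $M_A$ are continuous martingales from $0$ with $d\langle M_A,M_B\rangle=\one\{X_A=X_B\}\,dt$;
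\item $P_A$ is continuous and nondecreasing, and increases only on $\{t:X_A=X_{A-m}\}$;
\item the set $\{t:X_A=X_{A-m}\}$ almost surely has Lebesgue measure zero.
\end{itemize}

\subsection{Preliminaries}
We use the following known results.

\begin{lemma}\label{input}
There are constants $\alpha_1<\alpha_2<\alpha$ and $\sigma,\kappa,C,\gamma>0$, depending on $p$, with the following properties.
\begin{itemize}
\item[(i)] The probability that a site starts an open path of length $t$ but does not percolate is at most $Ce^{-\gamma t}$. So is the probability that none of $t$ consecutive sites percolates.
\item[(ii)] The probability that the origin percolates, and that $\min\Phi_{0,t}\{0\}>\alpha_1t$ or $\max\Phi_{0,t}\{0\}<\alpha_2t$, is at most $Ce^{-\gamma t}$.
\item[(iii)] $(r(\Phi_{0,n}\Z_{\le0})-\alpha n)/\sqrt n\Rightarrow N(0,\sigma^2)$. If random edges are instead open with probability $p+n^{-1/2}$, the limit is $N(\kappa,\sigma^2)$. Moreover $\kappa=d\alpha/dp$.
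\end{itemize}
\end{lemma}
\begin{proof}
For the bond model, (i), (ii) and the positivity of $\kappa$ follow from \cite{Dur}. The two limits in (iii), and differentiability, are in \cite{Kuc} and \cite{ScS}. In the SJ model every site percolates and the right edge is a Bernoulli walk. There the statements are elementary, with $\alpha=\sigma=1/2$ and $\kappa=1$.
\end{proof}

\begin{lemma}[\cite{RVV}, Section 2]\label{SJ}
For the directed SJ model with Bernoulli weights and $a_n=1$, $D_n\Rightarrow\B$. If each weight is resampled at rate $2/\sqrt n$, then $D_n$ converges jointly at finitely many dynamical times $\vartheta$ to the landscapes $\B(\vartheta)$ of the dynamical Brownian web.
\end{lemma}

\begin{lemma}[\cite{Vet}]\label{BE}
For the directed SJ model whose positive weights are standard exponential, $\P(\sqrt n\,S_n(y,1)>c)\to F_c(y)$ along even $n$, for all $c>0$ and $y\in\R$. Here $F_c(y)=\det(\mathrm{Id}-K_c)_{L^2(y,\infty)}$ is the Fredholm determinant of \cite[Theorem 1.1]{Vet}, a continuous function of $(c,y)$.
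\end{lemma}
\begin{proof}
In \cite{Vet}, exactly one edge out of each site is free and the other is exponential. By backward induction on the level, the cost from $(x,t)$ to a right half-line is nonincreasing in $x$. So a vertical edge of positive weight is never needed, and setting the vertical weights to zero changes nothing. The result is the SJ model.
\end{proof}

\section{Main results}\label{main}
\subsection{Statement of main results}
In the first theorem, $b$ and the law of the positive weights may depend on $n$. In the others they are fixed.

\begin{theorem}\label{inv}
Suppose $\Lambda_n(u)\to\Lambda(u)\in[0,\infty]$ for all but countably many $u>0$, where $\Lambda$ is nondecreasing and $\Lambda(0+)=0$. Then $D_n$ converges in law, in the epigraph sense, to a random function $\B_\Lambda$. The law of $\B_\Lambda$ depends only on $\Lambda$. It is the same for the bond and SJ models, and for all $p$ and $b$.
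\end{theorem}

In Theorem \ref{intro}(a), the choice $a_n=\delta$ gives $\Lambda=0$ on $(0,1)$ and $\Lambda=\infty$ on $(1,\infty)$. The Bernoulli SJ model has the same $\Lambda$, so $\B_\Lambda=\B$ by Lemma \ref{SJ}. In Theorem \ref{intro}(b), choose $a_n$ with $\Lambda_n(1)\to1$. Then $\Lambda(u)=u^\beta$, and we call the limit $\B_\beta$. Comparing the scales $n$ and $\lambda^2n$ gives
$$\B_\beta(\lambda x,\lambda^2s;\lambda y,\lambda^2t)\overset d=\lambda^{-1/\beta}\B_\beta(x,s;y,t)$$
as functions on $\R^4$. Part (c) is the next statement.

\begin{theorem}\label{class}
Suppose that $S_n(y,t)/a_n$ converges in law in $[0,\infty]$ for all $y\in\R$ and $t>0$, and that one of the limits gives positive mass to $(0,\infty)$. Then $D_n\Rightarrow\delta\B$ or $D_n\Rightarrow\delta\B_\beta$ for some $\delta,\beta\in(0,\infty)$.
\end{theorem}

Let $G_k$ be the largest eigenvalue of a $k\times k$ GUE matrix with standard normal diagonal entries. Let $W=\inf\{T(0,w):w\text{ percolates}\}$ and $v_n=(\lfloor\alpha n+y\sigma\sqrt n\rfloor,n)$.

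\begin{theorem}\label{point}
(a) Under the assumptions of Theorem \ref{intro}(a),
$$T(0,v_n)\Rightarrow W+W'+\delta\mathcal N_y\quad\text{in }[0,\infty].$$
The three terms are independent, $W'\overset d=W$, and $\mathcal N_y$ takes values in $\Z_{\ge0}$ with $\P(\mathcal N_y\le k)=\P(G_{k+1}\ge y)$.

(b) Suppose $\P(0<\tau\le u)\sim fu$ as $u\downarrow0$, with $f\in(0,\infty)$. Conditionally on $0$ percolating and $v_n$ percolating backward, the probability that $\kappa f\sigma^{-1}\sqrt n\,T(0,v_n)>c$ tends to $F_c(y)$ for every $c>0$.
\end{theorem}

\begin{theorem}\label{dyn}
Under the assumptions of Theorem \ref{intro}(a), take $a_n=\delta$ and resample each weight at rate $\sigma/(\kappa p(1-p)\sqrt n)$. Then $D_n$ converges jointly at finitely many dynamical times $\vartheta$ to $\B(\vartheta)$. In the same finite-dimensional sense, the rescaled collection of rightmost infinite open paths converges to the dynamical Brownian web.
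\end{theorem}

The last assertion is the conjecture of Schertzer and Sun \cite{ScS}, for finite-dimensional distributions.

\subsection{Outline of the proof of the main results}
\textbf{Section \ref{uniq}} proves a duality relation for the martingale problem. \textbf{Section \ref{lay}} shows that layered models converge to its solution. \textbf{Section \ref{epi}} squeezes FPP between two layered models and proves Theorem \ref{inv}. \textbf{Section \ref{cons}} proves the other three theorems. Two short lemmas are deferred to the \textbf{Appendix}.

\section{Duality for the martingale problem}\label{uniq}
Define an involution of $\mathbb O$ by $x^*_{j,c}=-x_{j,K-c}$. Let $w(x,y)=\max_{i\in I}(x_i-y_i)$, so that $w(x,y)=w(y^*,x^*)$.

\begin{theorem}\label{dual}
Let $X$ and $Y^*$ be independent solutions of the same martingale problem, with arbitrary initial laws. Then $w(X(t),Y(0))\overset d=w(X(0),Y(t))$ for all $t\ge0$.
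\end{theorem}
\begin{proof}
Fix $\phi\in C_c^\infty(\R)$ and let $F(s,t)=\E\phi(w(X(s),Y(t)))$. Since $F$ is continuous, it suffices to show that $\partial_sF=\partial_tF$ as distributions on $(0,\infty)^2$. Let $\mu$ be the measure $\P\otimes ds\otimes dt$, with $(s,t)$ restricted to a bounded square.

For fixed $y\in\mathbb O$, let $B,B'$ range over the level sets of the map $i\mapsto y_i$. For large $\theta$ define
$$w_\theta=\frac1\theta\log\sum_Be^{\theta(x_B-y_B)},\qquad \pi_B=e^{\theta(x_B-y_B-w_\theta)},\qquad Q_\theta=\sum_{B,B'}\pi_B\pi_{B'}\one\{x_B\ne x_{B'}\}.$$
Then $|w_\theta-w|\le C/\theta$. With $x=X(s)$, It\^o's formula gives
\begin{equation}\label{ito}
d\phi(w_\theta)=\phi'(w_\theta)\sum_B\pi_B\,dX_B+\tfrac12\phi''(w_\theta)(1-Q_\theta)\,ds+\tfrac\theta2\phi'(w_\theta)Q_\theta\,ds .
\end{equation}
We put $y=Y(t)$, take expectations, integrate against a test function of $(s,t)$, and let $\theta\to\infty$.

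\emph{The bounded terms.} By Lemma \ref{apriori}(b) and independence, $\mu$-almost everywhere there are no $i,i'$ with $x_i-x_{i'}=y_i-y_{i'}\ne0$. Then both $x$ and $y$ are constant on the set $S$ of maximizers of $x_i-y_i$. Let $B$ be the level set containing $S$. We have $\pi_B\to1$ and $Q_\theta\to0$. Moreover,
\begin{equation}\label{sym}
x_{B-u}=x_B\quad\Longleftrightarrow\quad S\cap(S-u)\ne\emptyset .
\end{equation}
The implication from right to left is clear. Conversely, suppose $i\in B$ and $x_{i-u}=x_B$. Since $x_i\ge x_{i-u}$, we get $i\in S$. Since $y_{i-u}\le y_i$, we get $i-u\in S$.

\emph{The reflection terms.} For almost every $t$ we have $y_{i-m}<y_i$ whenever $i-m$ is defined. On the support of $dP_B$, some $i\in B$ has $x_{i-m}=x_B$, and then $\pi_B\le e^{-\theta(y_i-y_{i-m})}\to0$. As $\E P_B(s)<\infty$, these terms vanish by dominated convergence. Hence
\begin{equation}\label{ds}
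\partial_sF=\E\Big[\tfrac12\phi''(w)+\phi'(w)\sum_{u<m}\nu_u\one\{S\cap(S-u)\ne\emptyset\}\Big]+\lim_{\theta\to\infty}\tfrac\theta2\,\E[\phi'(w_\theta)Q_\theta].
\end{equation}
The first expectation is unchanged when $(x,y)$ is replaced by $(y^*,x^*)$. So $\partial_tF$ satisfies the same formula, with $w_\theta^*=w_\theta(y^*,x^*)$ and $Q^*_\theta=Q_\theta(y^*,x^*)$ in the last term.

\emph{The singular terms cancel.} Put $\eps=3\theta^{-1}\log\theta$. Consider the set of distinct points
$$\Pi=\{(x_i,y_i):x_i-y_i\ge w-\eps\}\subset\R^2 .$$
Among the points $(x_i,y_i)$, the sum $Q_\theta$ uses the one with largest first coordinate on each horizontal line. The sum $Q_\theta^*$ uses the one with smallest second coordinate on each vertical line. Points outside $\Pi$ contribute $O(\theta^{-3})$ to either sum.

Let $E_1$ be the event that two points of $\Pi$ differ in both coordinates. Let $E_2$ be the event that two distinct points of $\Pi$ share a coordinate. Off $E_1$, both $Q_\theta$ and $Q^*_\theta$ are $O(\theta^{-3})$. Off $E_2$, both sums use every point of $\Pi$, so $Q_\theta-Q^*_\theta=O(\theta^{-3})$. Therefore
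$$|\phi'(w_\theta)Q_\theta-\phi'(w^*_\theta)Q^*_\theta|\le C\big(\theta^{-3}+\theta^{-1}\one_{E_1}+\one_{E_1\cap E_2}\big).$$

On $E_1$, there are $i,i'$ for which $x_i-x_{i'}$ and $y_i-y_{i'}$ are nonzero and within $\eps$ of each other. By Lemma \ref{apriori}(b), this has measure $O(\eps)$ in $(Y,t)$ for each fixed $x$, and measure $O(\eps)$ in $(X,s)$ for each fixed $y$. On $E_2$, either two coordinates of $x$ or two coordinates of $y$ differ by an amount in $(0,\eps]$. Each alternative involves only one of the two processes and has measure $O(\eps)$. By Fubini's theorem, $\mu(E_1)=O(\eps)$ and $\mu(E_1\cap E_2)=O(\eps^2)$. Since $\theta(\theta^{-3}+\eps/\theta+\eps^2)\to0$, the two limits agree.
\end{proof}

\section{Convergence of layered models}\label{lay}

\begin{theorem}\label{layered}
In a layered model, suppose the starting positions $X^n_{j,c}(s_j)$ converge. Then $X^n$ converges in law, locally uniformly. Between consecutive starting times, and after the last one, the sources present solve the martingale problem. The limit depends only on $m$, the rates and the starting data.
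\end{theorem}

In this section, a quantity is \emph{negligible} if it is $O(n^{-j})$ for every $j$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. The notation $\tO$ hides powers of $\log n$. A \emph{configuration} is an infinite subset of $\Z$ that is bounded above. Index sets $A,B$ involve only sources that have already started. Sums over levels run over $O(n)$ levels unless stated otherwise. Put
$$\ell=\lceil\log^2n\rceil,\qquad L=\ell^2,\qquad N=\lceil n^{1/10}\rceil .$$

\subsection{The process seen from its right edge}
Call a configuration $\xi$ \emph{good} if, with probability at least $1-e^{-\log^{3/2}n}$, some site of $(\xi\cap[r(\xi)-L,r(\xi)])\times\{0\}$ percolates. Positions never decrease along an open path. So the right edge of a good configuration w.o.p.\ never falls by more than $L$.

\begin{lemma}\label{good}
W.o.p., all the sets $\Phi_{t,t'}\xi_A(t)$ with $t\le t'\le n^2$ are good.
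\end{lemma}
\begin{proof}
By Lemma \ref{input}(i) and union bounds, the following hold in $[-n^3,n^3]^2$, except with probability $e^{-c\log^2n}$.
\begin{itemize}
\item Every site that starts an open path of length $\ell$ percolates.
\item No square of side $L$ contains more than $\log n$ arrows of cost zero.
\item Each initial half-line has a percolating site within $\ell$ of its end.
\end{itemize}
Let $\zeta=\Phi_{t,t'}\xi_A(t)$ and $j=\lceil\ell\log^{3/2}n\rceil$. Take a route of open edges and arrows that leads from an initial half-line to $(r(\zeta),t')$ within the budget.

If the route has at least $j$ steps, its last $j$ steps contain at most $K+\log n$ arrows. They therefore contain $\ell$ consecutive open edges, and the first of these starts at a percolating site. Its infinite open path crosses level $t'$ at a site of $\zeta$ within $\rho j\le L$ of $r(\zeta)$. If the route is shorter, the third property gives the same conclusion.

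Thus $\zeta\cap[r(\zeta)-L,r(\zeta)]$ contains a site percolating from level $t'$, except with probability $e^{-c\log^2n}$. The edges above level $t'$ are independent of $\zeta$. Markov's inequality and a union bound finish the proof.
\end{proof}

Two configurations are \emph{together} if they have the same right edge $r$ and agree on $[r-5L,r]$. They are \emph{apart} if their right edges differ by more than $10L$. Otherwise they are \emph{undecided}. The empty set is apart from every configuration. A \emph{window function} is a translation invariant function $f(\xi)=\tO(1)$ that depends only on $\xi\cap[r(\xi)-5L,r(\xi)]$. We write $\bar f=\E f(\Phi_{0,L^2}\Z_{\le0})$.

\begin{lemma}\label{mix}
The law of $r(\Phi_{0,\ell+1}\xi)-r(\Phi_{0,\ell}\xi)$ is the same for all configurations $\xi$, up to a negligible error in total variation. For a window function $f$, uniformly in $\xi$ and $N'\le N$,
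\begin{equation}\label{erg}
\E\Big|\sum_{t<N'}\big(f(\Phi_{0,t}\xi)-\bar f\big)\Big|=\tO(\sqrt N).
\end{equation}
\end{lemma}
\begin{proof}
Drive all initial configurations by one i.i.d.\ sequence of layers of edges, translating each layer so that its origin is at the current right edge. Follow the open cluster of the rightmost site. While it survives, its right end is the right edge of every one of the processes, by \eqref{planar}. Its lifetime is therefore the same for all of them. When it dies, start again from the current rightmost site.

By Lemma \ref{input}(i), the time of the last restart has an exponential tail. After that time the increments of all right edges agree, which proves the first claim. By \eqref{planar} and Lemma \ref{input}(ii), w.o.p.\ the windows of length $5L$ also agree at time $L^2$. The Markov property then shows that $\E f(\Phi_{0,t}\xi)-\bar f$ is negligible for all $\xi$ and $t\ge L^2$. So the product of two terms of the sum that are more than $L^2$ apart has negligible mean. The second moment of the sum is thus $\tO(N)$.
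\end{proof}

\begin{lemma}\label{meet}
There is $c>0$ such that the following holds for large $n$. If $\xi,\xi'$ are good, $d\ge L$ is an integer and $|r(\xi)-r(\xi')|\le d$, then $\P(r(\Phi_{0,d^2}\xi)=r(\Phi_{0,d^2}\xi'))\ge c$.
\end{lemma}
\begin{proof}
By \eqref{planar}, w.o.p.\ both right edges lie between those of the half-lines $(-\infty,x]$ and $(-\infty,x+2d]$, where $x=\min(r(\xi),r(\xi'))-L$. Let $\pi$ be the rightmost open path from the second half-line to level $d^2$. The event that $\pi$ equals a given path depends only on edges lying weakly to the right of that path. Resampling those edges produces a percolation configuration independent of $\pi$.

By Lemma \ref{input}(iii), with probability bounded below, the new configuration has an open path from $(-\infty,x]$ that ends weakly to the right of $\pi$. Either $\pi$ starts in $(-\infty,x]$, or this path meets $\pi$ before using any resampled edge. In both cases the end of $\pi$ is reached from $(-\infty,x]$ in the original configuration. The two half-lines then have the same right edge.
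\end{proof}

\begin{lemma}\label{merge}
Fix $t,A,B$. Let $\zeta_j=\Phi_{t,t+j}\xi_A(t)$ and $\zeta'_j=\Phi_{t,t+j}\xi_B(t)$, and let $j_*$ be the first $j$ at which they are together. The expected number of $j<j_*\wedge N$ at which they are not apart is $\tO(1)$. W.o.p.\ they are together for all $j\in[j_*+L^2,N]$.
\end{lemma}
\begin{proof}
Suppose the two sets are good and not apart at time $j$. By Lemma \ref{meet}, with probability bounded below they have the same right edge at time $j+100L^2$, and that site percolates. By \eqref{planar} and Lemma \ref{input}(ii), they are then w.o.p.\ together $L^2$ steps later. The expected number in question is therefore at most $C\sum_j\P(j<j_*\le j+101L^2)+o(1)=O(L^2)$.

If $j_*\le N$, then w.o.p.\ the common window at time $j_*$ contains a percolating site. The cluster of that site has width at least $5L$ from $L^2$ steps on. Now \eqref{planar} gives the second claim.
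\end{proof}

\subsection{A corrected right edge}
For a configuration $\xi$, define
$$h(\xi)=\E\max_{x\in\xi}\psi(x),\qquad \psi(x)=\max\big(r(\Phi_{0,\ell}\{x\}),\,x-2L\big).$$
The function $h$ is increasing and commutes with translations. It satisfies $|h-r|\le2L$ and depends only on $\xi\cap[r(\xi)-3L,r(\xi)]$. For $y>r(\xi)$,
\begin{equation}\label{gain}
h(\xi\cup\{y\})-h(\xi)\ge\E\big(\psi(y)-\max_{x<y}\psi(x)\big)^+=h(\Z_{\le y})-h(\Z_{\le y-1})=1 .
\end{equation}

Let $\chi$ be the indicator that $r(\Phi_{t,t+1}\xi_A(t))\ge r(\xi_A(t))-L$. Let $\xi'_A$ be the set obtained at level $t+1$ if the arrows of cost $m$ in this step are ignored. Define
\begin{align*}
\Delta_A(t)&=\chi\,[h(\Phi_{t,t+1}\xi_A(t))-h(\xi_A(t))-\alpha],\\
\Gamma'_A(t)&=\chi\,[h(\xi'_A)-h(\Phi_{t,t+1}\xi_A(t))],\\
\Gamma''_A(t)&=\chi\,[h(\xi_A(t+1))-h(\xi'_A)].
\end{align*}
By Lemma \ref{good}, w.o.p.\ these three terms add up to the increments of $h_A(t)=h(\xi_A(t))-\alpha t$. Each is $O(L)$ and is determined by the sites, edges and arrows within $5L$ of $r(\xi_A(t))$. The terms $\Gamma'_A$ and $\Gamma''_A$ are nonnegative. Let $\Gamma_A$ be their sum, and let $\F_t$ be generated by the layers below level $t$.

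\begin{lemma}\label{mean}
If $\xi_A(t)$ is good, then $\E[\Delta_A(t)\mid\F_t]=\tO(1/n)$.
\end{lemma}
\begin{proof}
Let $r_j=r(\Phi_{0,j}\xi)$ with $\xi$ good. W.o.p.\ $r_0-L\le r_j\le r_0+j$ for all $j$, and then the truncations in $h$ and $\chi$ have no effect. So the mean in question is $\E[(r_{\ell+1}-r_\ell)\vee(-2L)]-\alpha$, up to a negligible error. By Lemma \ref{mix}, this is a number $e_n$ independent of $\xi$, again up to a negligible error.

Run the model without arrows from $\Z_{\le0}$ for $n^2$ steps. Chebyshev's inequality for martingales shows that the right edge is $(\alpha+e_n)n^2+\tO(n)$ with probability tending to one. Lemma \ref{input}(iii) forces $e_n=\tO(1/n)$.
\end{proof}

Next we compute the mean gain. For $\tilde\xi\subset\xi$, let
$$g(\xi,\tilde\xi)=\sum_e\E\big[\chi\,\{h(\Phi_{0,1}\xi\cup\{e^+\})-h(\Phi_{0,1}\xi)\}\ \big|\ e\text{ is not open}\big].$$
The sum is over the random edges leading forward from $\tilde\xi\times\{0\}$, and $e^+$ is the position of the upper end of $e$. Then $g(\xi):=g(\xi,\xi)$ is a window function and $0\le g(\xi,\tilde\xi)\le g(\xi)$. The upper bound is attained if the two sets are together, and the lower bound if they are apart. The window contains two arrows of cost less than $m$ with probability $\tO(1/n)$, so
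\begin{equation}\label{drift}
\E[\Gamma'_A(t)\mid\F_t]=\sum_{u<m}q_u\,g(\xi_A(t),\xi_{A-u}(t))+\tO(1/n).
\end{equation}
In the sparse case the same formula holds for $\Gamma_A$, with the sum over $u\le m$ and error $\tO(q_m^2)$.

Finally we bound $\Gamma''_A$, which vanishes if $A-m=\emptyset$. Otherwise $h_{A-m}\le h_A$, and $\Gamma''_A(t)>0$ forces $h_A(t+1)\le h_{A-m}(t)+CL$. Looking at the last such $t$ in an interval of levels, we find that w.o.p., on every interval,
\begin{equation}\label{sko}
\sum\Gamma''_A\le\osc h_{A-m}+\osc\Big(\sum\Delta_A\Big)+CL .
\end{equation}
Here $\osc$ is the oscillation on the interval, and $\sum\Delta_A$ is the process of partial sums. Use \eqref{drift}, Doob's inequality and induction on the largest budget in $A$. This gives
\begin{equation}\label{total}
\E\sum_t\Gamma_A(t)=\tO(\sqrt n).
\end{equation}

\subsection{Averaging}
Let $V^n_{AB}(t)$ be $1/n$ times the number of levels $j<nt$ at which $\xi_A(j)$ and $\xi_B(j)$ are together.

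\begin{lemma}\label{avg}
The expected fraction of levels at which $\xi_A$ and $\xi_B$ are undecided is $\tO(n^{-1/20})$. For a window function $f$ and $t$ in a bounded interval,
$$\E\sup_t\Big|\frac1n\sum_{j<nt}f(\xi_A(j))\one\{\xi_A(j),\xi_B(j)\text{ together}\}-\bar f\,V^n_{AB}(t)\Big|=\tO(n^{-1/20}).$$
In the dense case, $\E V^n_{A,A-m}(t)\to0$.
\end{lemma}
\begin{proof}
Divide the levels into blocks of length $N$, and put $d=3\rho N$. For a block starting at level $t$, let $E_t$ be the event that $r(\xi_{A-m}(t))\ge r(\xi_A(t))-d$.

We first show that $E_t$ is rare in the dense case. Let $t'=t+d^2$, and suppose that $E_t$ holds and both sets are good. By Lemma \ref{meet}, with probability bounded below, $\Phi_{t,t'}\xi_A(t)$ and $\Phi_{t,t'}\xi_{A-m}(t)$ have the same right edge $x$, and there is an arrow of cost $m$ from $(x,t')$ to $(x+2,t'+1)$. By \eqref{gain}, the nonnegative variable
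$$h(\xi_A(t'+1))-h(\Phi_{t,t'+1}\xi_A(t))$$
is then at least one. Expand both terms into increments, and apply Lemmas \ref{good} and \ref{mean} to each. Up to a negligible error, we get
$$c\,\P(E_t)\le\E\sum_{j=t}^{t'}\Gamma_A(j)+\tO(d^2/n)\,\P(E_t).$$
On summing over blocks, each level is counted $O(N)$ times. By \eqref{total}, the expected fraction of blocks in which $E_t$ holds is $\tO(N^2n^{-1/2})$. In the other blocks, $\xi_A$ and $\xi_{A-m}$ w.o.p.\ stay apart. This proves the last claim.

Call a block \emph{calm} if $\xi_A(t+j)$ and $\Phi_{t,t+j}\xi_A(t)$ are together for all $A$ and all $j\le N$. A route within the block that ends at or to the right of $r(\xi_A(t))-6L$ stays within $d$ of $r(\xi_A(t))$. Off $E_t$, it cannot use an arrow of cost $m$. This region contains an arrow that is not dense with probability $O(N^2n^{-2/5})$. Also, w.o.p.\ the right edge does not fall by more than $L$. Hence, in both cases, the expected fraction of blocks that are not calm is $\tO(n^{-1/5})$.

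In a calm block we may replace $\xi_A,\xi_B$ by the sets $\zeta_j,\zeta_j'$ of Lemma \ref{merge}. These are undecided at $\tO(1)$ levels on average. The indicator that they are together w.o.p.\ equals $\one\{j\ge j_*\}$, except at $L^2$ levels. By the strong Markov property at $j_*$ and \eqref{erg}, the block contributes $\tO(\sqrt N)$ to the centred sum. Summing over blocks gives the error $\tO(N^{-1/2})$.
\end{proof}

\subsection{Proof of Theorem \ref{layered}}
Let $v(\xi_A(t))=\E[\Delta_A(t)^2\mid\F_t]$. This is a window function. If $\xi_A$ and $\xi_B$ are together, then $\Delta_A=\Delta_B$. If they are apart, then $\Delta_A$ and $\Delta_B$ are conditionally independent. By Lemmas \ref{mean} and \ref{avg}, the sums $n^{-1/2}\sum_{j<nt}\Delta_A(j)$ are, up to errors tending to zero, martingales with jumps $\tO(n^{-1/2})$ and predictable covariations $\bar v\,V^n_{AB}$.

The difference between $\sum\Gamma'_A$ and its compensator has variance $\tO(\sqrt n)$. So \eqref{drift} and Lemma \ref{avg} give, locally uniformly in $L^1$,
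\begin{equation}\label{lln}
n^{-1/2}\sum_{j<nt}\Gamma'_A(j)=\sum_{u<m}\sqrt n\,q_u\,\bar g\,V^n_{A,A-u}(t)+o(1).
\end{equation}

The numbers $\bar v$ and $\bar g$ depend on $n$, but not on the arrows. Take first the model without arrows. The martingale central limit theorem and Lemma \ref{input}(iii) force $\bar v\to\sigma^2$. Next take the model with only arrows of cost zero, and $q_0=n^{-1/2}$. Now \eqref{lln} and Lemma \ref{input}(iii) force $\bar g\to\kappa$.

With $\bar v$ and $\bar g$ bounded, the proof of \eqref{total} gives $\E\sum\Gamma_A=O(\sqrt n)$. In the sparse case we also have
$$\E\sum_{j<nt}\Gamma_A(j)\ge nq_m\big(\bar g\,\E V^n_{A,A-m}(t)-o(1)\big).$$
Since $\sqrt n\,q_m\to\infty$, we conclude that $\E V^n_{A,A-m}\to0$ in this case too.

The martingales are tight with continuous limits. They are bounded in $L^4$ by Burkholder's inequality. The functions $V^n_{AB}$ are asymptotically Lipschitz. By \eqref{lln}, \eqref{sko} and induction on the budget, the rescaled sums of $\Gamma'_A$ and $\Gamma''_A$ are also tight with continuous limits. Take a joint subsequential limit, with the filtration that it generates. It satisfies
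$$dX_A=dM_A+\sum_{u<m}\nu_u\,dV_{A,A-u}+dP_A,\qquad d\langle M_A,M_B\rangle=dV_{AB},\qquad dV_{AA}=dt,\qquad V_{A,A-m}=0 .$$
The measure $dP_A$ is carried by $\{X_A=X_{A-m}\}$, and $dV_{AB}$ is carried by $\{X_A=X_B\}$.

The quadratic variation of a continuous semimartingale does not charge its zero set. For $X_A-X_B$, this says that $\one\{X_A=X_B\}(dt-dV_{AB})=0$. Therefore $dV_{AB}=\one\{X_A=X_B\}\,dt$, and $X$ solves the martingale problem.

In particular, solutions exist from every starting point. For $y\in\mathbb O$, fix a solution $Y^*$ started from $y^*$. Apply Theorem \ref{dual} to $X(s+\cdot)$, conditioned on any event of positive probability from before time $s$. If no source starts in $(s,s+t)$, we obtain
$$\P\big(X(s+t)\le y\mid\text{the past up to time }s\big)=\P(x\le Y(t))\big|_{x=X(s)} .$$
These probabilities determine a law on $\mathbb O$. Indeed, a general $y\in\R^I$ can be replaced by $(\min_{c'\ge c}y_{j,c'})_{j,c}\in\mathbb O$. So all finite-dimensional distributions of $X$ are determined, and the limit is unique.\qed

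\section{Epigraph convergence}\label{epi}
Throughout this section we assume the hypotheses of Theorem \ref{inv}.

\subsection{Approximating fronts with layered models}
Fix an integer $J\ge2$ and a bound $c_0$ on the costs of interest. Choose $\eta>0$ such that $\Lambda(J\eta)<\infty$ and $\Lambda_n\to\Lambda$ at all multiples of $\eta$. Put $\eta'=(1-1/J)\eta$ and take $K\ge\max(J,c_0/\eta')$. Let $m$ be the least integer with $\Lambda(m\eta)=\infty$, or $K+1$ if that is smaller. Then $m>J$, and $b>(m-1)\eta a_n$ for large $n$. So a path of cost at most $c_0a_n$ has at most $c_0/\eta$ backward steps. Take $\rho=\lceil c_0/\eta\rceil+2$.

We define a slow and a fast layered model. In both, an edge with $\tau/a_n\in((u-1)\eta,u\eta]$ and $J<u<m$ is an arrow of cost $u$.

The \emph{slow model} has no arrows of cost zero. If $m\le K$, it has the following arrows of cost $m$. If $b\le m\eta a_n$, they are the zigzags
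$$(x,t)\to(x+1,t+1)\to(x+1,t)\to(x+2,t+1)$$
along three open edges, which are dense arrows. Otherwise they are the edges with $\tau/a_n\in((m-1)\eta,m\eta]$, thinned independently to density at most $n^{-2/5}$, which are sparse arrows. Both alternatives have the same limit. A slow arrow of cost $u$ is a path of true cost at most $u\eta a_n$.

In the \emph{fast model}, edges with $0<\tau/a_n\le J\eta$ are arrows of cost zero, and all possible arrows of cost $m$ are present. Cut a path of cost at most $c_0a_n$ at its first visits to successive levels. Each piece is an open edge, or can be replaced by a fast arrow of some cost $u$, where the true cost of the piece is at least $u\eta'a_n$. After its first visit to its final level, the path moves by at most $\rho$ sites.

Start all budgets of a source from the half-line of $z$. For $c\le c_0$ and all $t$ we get
\begin{equation}\label{sand}
X^{n,\mathrm{slow}}_{z,\lfloor c/\eta\rfloor}(t)\ \le\ R_n(z,c,t)\ \le\ X^{n,\mathrm{fast}}_{z,\lfloor c/\eta'\rfloor}(t)+O(n^{-1/2}).
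\end{equation}

Let $R$ be a subsequential limit in law of the family $R_n(z,c,t)$, indexed by rational $z=(x,s)$, $c>0$ and $t>s$. Any countable set of further parameters can be added. Let $\tilde R$ be another such limit, possibly for another model with the same $\Lambda$.

\begin{lemma}\label{compare}
If $c_i<\tilde c_i$ for finitely many $i$, then the vector $(R(z_i,c_i,t_i))_i$ is stochastically dominated by $(\tilde R(z_i,\tilde c_i,t_i))_i$.
\end{lemma}
\begin{proof}
The fast and slow models have the same rates, except that the fast model has $\nu_0=\Lambda(J\eta)$. In \eqref{MP} this is a constant drift. Let $s_0$ be the earliest starting time. Subtracting $\nu_0(t-s_0)$ turns the fast limit into the slow limit, with starting points moved to the left. The limits are monotone in their starting points, since the layered models are. So the fast limit is dominated by the slow limit plus $\Lambda(J\eta)(t-s_0)$.

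Choose $J$ with $c_i/\eta'\le\tilde c_i/\eta$ for all $i$. By Theorem \ref{layered}, the slow limit is the same for the two models. Apply \eqref{sand} to each of them and let $\eta\to0$.
\end{proof}

Define $d(z;y,t)=\inf\{c\in\mathbb Q_{>0}:R(z,c,t)>y\}$ at rational points with $s<t$, and $d=\infty$ elsewhere. We define $\B_\Lambda$ as the largest lower semicontinuous function below $d$. The function $d$ is determined by the right limits $R(z,c+,t)$. By Lemma \ref{compare}, its law depends only on $\Lambda$.

\subsection{Proof of Theorem \ref{inv}}
We work in rescaled coordinates. For $c,\eps,M>0$, let $\omega_n$ be the infimum of the $\delta>0$ for which some path of cost at most $ca_n$ leads from a point $(x,s)\in[-M,M]^2$ to a point $(x',s')$ with $x'\ge x+\eps$ and $s'\le s+\delta$.

\begin{lemma}\label{modulus}
$\limsup_n\P(\omega_n<\delta)\le C\delta$, where $C$ depends on $c,\eps,M$ and $\Lambda$.
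\end{lemma}
\begin{proof}
Given such a path, choose $z_0=(x_0,s_0)\in\frac\eps4\Z\times\delta\Z$ with $x_0-x\in(\eps/4,\eps/2]$ and $s-s_0\in[\delta,2\delta)$. The path has boundedly many backward steps, so it stays in the time interval $[s_0,s_0+4\delta]$. Let $\pi$ be the rightmost infinite open path from the half-line of $z_0$. By Lemma \ref{good}, it is w.o.p.\ within $L$ sites of the right edge of that half-line.

If $\pi$ stays within $\eps/4$ of $x_0$ on this interval, then the given path crosses it. Following $\pi$ and then the given path shows that $R_n(z_0,c,s')\ge x_0+\eps/2$. So the right edge or the fast front from $z_0$ moves by at least $\eps/5$ in time $4\delta$. By Theorem \ref{layered} and Lemma \ref{apriori}(a), this has limiting probability $O(\delta^2)$. There are $O(1/\delta)$ choices of $z_0$.
\end{proof}

From any subsequence, extract a further one and use Skorokhod's representation, on a space that also carries the weights. We may assume that almost surely $R_n\to R$, and that $\omega_n$ has a positive limit in $(0,\infty]$, for all rational parameters. By the Borel--Cantelli lemma, an event that holds w.o.p.\ holds for all large $n$. We check the two conditions for $D_n\to\B_\Lambda$.

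\emph{The lower bound.} Suppose paths of cost at most $ca_n$, with $c$ rational, join points converging to $(x,s)$ and $(y,t)$ along a subsequence. We must show that $\B_\Lambda(x,s;y,t)\le c$. The bound on backward steps gives $s\le t$.

If $s=t$, Lemma \ref{modulus} gives $y\le x$. For rational $z'=(x',s')$ and $y'<x'$, the front from $z'$ dominates a Brownian motion. Hence $\P(d(z';y',t')=0)\to1$ as $t'\downarrow s'$. It follows that $\B_\Lambda(x,s;y,s)=0$.

If $s<t$, fix a rational $\eps>0$. Take rational $x'\in(x+2\eps,x+3\eps)$, and rational $s'<t'$ in $(s,t)$ sufficiently close to $s$ and $t$. By Lemma \ref{modulus}, the paths reach time $s'$ to the left of $x'$. They reach time $t'$ to the right of $y-3\eps$, since otherwise they would afterwards travel from near $y-2\eps$ to near $y$ too quickly. Thus
\begin{equation}\label{lower}
R((x',s'),c,t')\ge y-3\eps .
\end{equation}
So $d\le c$ at points arbitrarily close to $(x,s;y,t)$, as required.

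\emph{The upper bound.} The function $u\mapsto\inf\{\limsup D_n(u_n):u_n\to u\}$ is lower semicontinuous, and the infimum is attained, by a diagonal argument. It is therefore enough to bound it by $d$.

Let $d(z;y,t)<c$ with $c$ rational. For large $n$, a path of cost at most $ca_n$ leads from the half-line of $z$ to the right of $(y,t)$. Keep the part between its last visit to the initial level and its next visit to the final level. This moves its endpoints by a bounded number of sites.

W.o.p.\ there is a percolating site $v$ between $L$ and $2L$ sites to the right of $z$. Likewise there is a backward percolating site $w$ between $L$ and $2L$ sites to the left of $(y,t)$. Since $\alpha_1<\alpha$, Lemma \ref{input}(ii) shows that w.o.p.\ an open path from $v$ ends to the left of $w$. Lemma \ref{cross} gives $T(v,w)\le ca_n$. This proves the upper bound.\qed

\medskip
The proof also identifies the law of $\B_\Lambda$ at a fixed point. Combine \eqref{lower} with \eqref{sand}, using the translation invariance and continuity in time of the layered limits. Together with $\B_\Lambda\le d$, this gives, for $c_1<c_2<c_3$,
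$$\P(R(0,c_1,t)>y)\le\P(\B_\Lambda(0,0;y,t)\le c_2)\le\P(R(0,c_3,t)\ge y).$$

\section{Classification, limit laws and dynamics}\label{cons}
\subsection{Proof of Theorem \ref{class}}
Let $X^\lambda$ be the solution with one source started at $0$, with $m>K$, and with $\nu_1=\lambda$ as its only nonzero rate. Put $Z_k=X^\lambda_k-X^\lambda_{k-1}$. Then
$$X^\lambda_k(t)=M_k(t)+\lambda t-\lambda\Leb\{s\le t:Z_k(s)\ne0\},$$
where $M_k$ is a standard Brownian motion. In particular $\sum_k\E Z_k(s)\le\lambda s$. By Lemma \ref{apriori}(b) and Markov's inequality, for every $\eps>0$,
$$\E\Leb\{s\le t:Z_k(s)\ne0\}\le\eps(\sqrt t+\lambda t)+\eps^{-1}\int_0^t\E Z_k(s)\,ds .$$
Take $\eps=t^{3/4}$ with $k=1$, or let $k\to\infty$ and then $\eps\to0$. We obtain
\begin{equation}\label{facts}
\E X_1^\lambda(t)\sim\lambda t\quad(t\to0),\qquad X_k^\lambda(t)\Rightarrow N(\lambda t,t)\quad(k\to\infty).
\end{equation}

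Let $S$ be the limit of $S_n(y,t)/a_n$. By Helly's theorem, $\Lambda_n$ has subsequential limits. Let $\Lambda$ be one of them and let $c$ be a continuity point. We claim that for finite $\lambda\le\Lambda(c)$ and $k\ge1$,
\begin{equation}\label{two}
\P(S<c)\le\P\big(N(\Lambda(c)t,t)\ge y\big),\qquad\P(S\le kc)\ge\P(X_k^\lambda(t)>y).
\end{equation}
For the first bound we may assume $\Lambda(c)<\infty$, so that $b>ca_n$. Make all edges with $\tau\le ca_n$ free and apply Theorem \ref{layered}. For the second, if $b>ca_n$, thin the edges with $0<\tau\le ca_n$ to arrows of cost one and rate $\lambda$. If $b\le ca_n$, use zigzags as dense arrows with $m=1$. They have the same limit as the model with all arrows present, which dominates $X^\lambda$.

Suppose two subsequential limits differ at a common continuity point. After relabelling, there are $c_1<c_2$ and a finite $\lambda$ with $\Lambda(c_2)<\lambda\le\tilde\Lambda(c_1)$. Using \eqref{two} for all $y$ gives $\E X_1^\lambda(t)\le\Lambda(c_2)t$, which contradicts \eqref{facts}. So $\Lambda_n$ converges. If its limit $\Lambda$ were constant, then \eqref{facts} and \eqref{two} would give $\P(S\le\eps)\ge\P(S<1/\eps)$ for all $\eps>0$. This would mean $S\in\{0,\infty\}$ for all $(y,t)$, which is excluded.

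If $\Lambda$ is finite and positive on some interval, then $a_n\to0$. The convergence lemma for regular variation \cite[VIII.8, Lemma 3]{Fel} then shows that $\Lambda(u)=(u/\delta)^\beta$, and $\beta>0$ because $\Lambda$ is not constant. Otherwise $\Lambda$ jumps from $0$ to $\infty$ at some $\delta\in(0,\infty)$. In both cases, apply Theorem \ref{inv} with $\delta a_n$ in place of $a_n$.\qed

\subsection{Proof of Theorem \ref{point}}
We first find the limit of $S_n(y,1)/a_n$. In case (a), take $a_n=\delta$. All finite rates in \eqref{sand} vanish, and $m\eta\to1$ as $\eta\to0$. For a budget $c$, the martingales $M_c,M_{c-m},M_{c-2m},\dots$ have zero covariations. They are thus independent Brownian motions, and each $X_c$ is the Skorokhod reflection of $M_c$ off $X_{c-m}$. Hence $X_c(1)$ is the Brownian last passage value across $\lfloor c/m\rfloor+1$ lines. It has the law of $G_{\lfloor c/m\rfloor+1}$ by \cite{Bar,GTW}. Now \eqref{sand} gives $S_n(y,1)\Rightarrow\delta\mathcal N_y$.

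In case (b), take $a_n=\sigma/(\kappa f\sqrt n)$, so that $\Lambda(u)=u$. The model of Lemma \ref{BE} has the same $\Lambda$. Lemma \ref{compare} and the continuity of $F$ give $\P(S_n(y,1)>ca_n)\to F_c(y)$.

Write $v_n=(x_n,n)$. Let $S_n^\pm$ be the least cost of a path between levels $L$ and $n-L$ that leads from $(-\infty,\mp2L]\times\{L\}$ to $[x_n\pm2L,\infty)\times\{n-L\}$. The bounds \eqref{sand} apply to such paths. So $S_n^\pm/a_n$ have the limit law just found.

Let $W_n$ be the least cost of a path with at most $L/4$ steps from $0$ to a site that starts an open path of length $\ell$. Define $W_n'$ at $v_n$ using the symmetry $(x,t)\mapsto(-x,-t)$. By Lemma \ref{input}(i), w.o.p.\ all these sites percolate, and $W_n\to W$ in probability. The three objects $W_n$, $W'_n$ and $(S_n^-,S_n^+)$ depend on disjoint sets of edges.

Lemmas \ref{input}(ii) and \ref{cross} show that w.o.p.
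$$T(0,v_n)\le W_n+W'_n+S_n^+ .$$
Conversely, a path of bounded cost from $0$ to $v_n$ has boundedly many backward steps. It therefore contains a path counted in $S_n^-$, disjoint from its first and last $L/4$ steps. In case (a), all but boundedly many of its steps are open forward steps. So its first and last $L/4$ steps each contain an open path of length $\ell$, and its cost is at least $W_n+W_n'+S_n^-$. This proves (a).

In case (b), the conditioning event w.o.p.\ coincides with $\{W_n=W_n'=0\}$. This event has probability bounded below and is independent of $S_n^\pm$. On it, $S_n^-\le T(0,v_n)\le S_n^+$ with probability tending to one.\qed

\subsection{Proof of Theorem \ref{dyn}}
Assign a dynamical time to each source, and let the source evolve in the slow or fast model built from the weights at that time. There are no arrows of cost less than $m$. For a nonempty proper subset $U$ of the sources, let $q_U$ be the probability that a random edge is open for exactly the sources in $U$. Then $\kappa\sigma^{-1}\sqrt n\,q_U\to\mu_U$. If $U$ consists of the sources on one side of a gap between consecutive dynamical times, $\mu_U$ is the length of that gap. Otherwise $\mu_U=0$. These rates are the same in the SJ model of Lemma \ref{SJ}.

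Let $A_U=\{(j,c)\in A:j\in U\}$. We claim that Theorem \ref{layered} holds with the drift in \eqref{MP} replaced by
\begin{equation}\label{newdrift}
\sum_U\mu_U\big(\one\{X_{A_U}=X_A\}-\one\{1\in U\}\big).
\end{equation}
This drift is bounded, so Lemma \ref{apriori} is unchanged. In Theorem \ref{dual}, replace \eqref{sym} by the observation that $x_{B_U}=x_B$ if and only if $S_U\ne\emptyset$. This condition is again invariant under $(x,y)\mapsto(y^*,x^*)$, so the duality holds.

In Section \ref{lay}, let $\Phi$ use the open edges of source $1$. For a single index $i$, the set $\Phi_{t,t'}\xi_i(t)$ has the same law as in the static model. A finite union of good sets is good, so Lemma \ref{good} holds. If $r(\xi_{A-m})\ge r(\xi_A)-d$, then $r(\xi_{i-m})\ge r(\xi_i)-d$ for some $i\in A$. So the bound on $E_t$, and the fact that $\{X_A=X_{A-m}\}$ is a null set, follow from the static case for single sources. Resampled edges have density $O(n^{-1/2})$, so the count of calm blocks is unchanged. Thus Lemma \ref{avg} holds.

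The term $\Gamma'_A$ now records the effect of the resampled edges. Multiply $\Gamma'_A$ and $\Gamma''_A$ by the indicator that $r(\xi'_A)\ge r(\xi_A(t))-L$, which is w.o.p.\ one. An edge with pattern $U$ is used by $\xi'_A$ exactly when its tail is in $\xi_{A_U}$. It is used by $\Phi_{t,t+1}\xi_A$ exactly when its tail is in $\xi_A$ and $1\in U$. So, for good sets, \eqref{drift} becomes
$$\E[\Gamma'_A\mid\F_t]=\sum_Uq_U\big(g(\xi_A,\xi_{A_U})-\one\{1\in U\}g(\xi_A)\big)+\tO(1/n).$$
Since $\Gamma'_A$ may be negative, we add $\osc(\sum\Gamma'_A)$ to the right side of \eqref{sko}. By Lemma \ref{avg}, the rescaled sum has a Lipschitz limit. Tightness and passage to the limit are as before, and they yield \eqref{newdrift}.

By \eqref{sand}, the joint law of the functions $d$ at the chosen dynamical times is the same as for the SJ model. The proof of Theorem \ref{inv} applies at each of these times separately. Lemma \ref{SJ} then gives the first assertion.

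For the second, take budget zero. The rightmost infinite open paths from finitely many given points are w.o.p.\ within $L$ of the right edges. They therefore have the same joint limit as the right edges of the SJ model, which are the walks of the dynamical discrete web. That limit is given by the dynamical Brownian web \cite{NRS}. At each dynamical time, the whole collection of paths converges to a Brownian web \cite{SaS}. A Brownian web is the closure of its paths from rational points, so the joint limit is identified.\qed

\section{Appendix}
\begin{lemma}\label{apriori}
Let $X$ solve the martingale problem.
\begin{itemize}
\item[(a)] On any interval of length $\delta\le1$, $\E(\osc X_A)^4\le C\delta^2$. Also $\E P_A(t)<\infty$.
\item[(b)] Let $Z=X_i-X_{i'}$, and let $C_t<\infty$ be the expected total variation on $[0,t]$ of its finite variation part. For every Borel set $H\subset\R$,
$$\E\Leb\{s\le t:Z(s)\in H\setminus\{0\}\}\le(\sqrt t+C_t)\Leb(H).$$
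\end{itemize}
\end{lemma}
\begin{proof}
Each $M_A$ is a standard Brownian motion, and $P_A=0$ if $A-m=\emptyset$. Otherwise, consider the last time in the interval at which $X_A=X_{A-m}$. Since $X_A\ge X_{A-m}$, we get $\osc P_A\le\osc X_{A-m}+\osc M_A+C\delta$. Induction on the largest budget in $A$ proves (a).

By Tanaka's formula, the local time of $Z$ at any point has mean at most $\sqrt{2t}+2C_t$. Since $d\langle Z\rangle=2\one\{Z\ne0\}\,ds$, the occupation formula gives (b).
\end{proof}

\begin{lemma}\label{cross}
Let $v=(x,s)$ and $w=(y,t)$ be sites with $s<t$. Suppose an open path $\pi$ from $v$ reaches level $t$ to the left of $w$, and an open path $\pi'$ leads from level $s$ to $w$. Let $\gamma$ be a path between levels $s$ and $t$ from $(-\infty,x]\times\{s\}$ to $[y,\infty)\times\{t\}$. Then $T(v,w)$ is at most the cost of $\gamma$.
\end{lemma}
\begin{proof}
If $\pi$ and $\pi'$ meet, then $T(v,w)=0$. Otherwise $\pi$ lies to the left of $\pi'$ at every level. Then $\gamma$ meets $\pi$ and later meets $\pi'$. Follow $\pi$, then $\gamma$, then $\pi'$.
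\end{proof}

\end{document}
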